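\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\MCG}{\mathit{MCG}}

\title{The range of bounded cohomology for\\ subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be any subgroup of a mapping class group and let $E$ be a reflexive or separable dual Banach $G$--module. We determine all degrees in which $H^n_b(G;E)$ is nonzero. It vanishes for $0<n<2r$ and is infinite dimensional for $n\ge 2r$, where $r$ is read off from $E$ and the canonical reduction of $G$. More precisely, every class of degree $n$ is a sum of classes that each involve at most $n/2$ pieces of the surface, and we find exactly which numbers of pieces occur.
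\end{abstract}

\section{Introduction}

A \emph{module} for a countable group $G$ is a real Banach space $V$ on which $G$ acts by linear isometries. We will be interested in dual modules $E=V^*$. The bounded cohomology $H^n_b(G;E)$ is the cohomology of the complex of bounded equivariant maps $G^{n+1}\to E$, and the supremum norm gives it a seminorm. A class is \emph{exact} if it is zero in ordinary cohomology. The exact classes in $H^2_b(G;\R)$ form the space $\widetilde{QH}(G)$ of quasi-homomorphisms modulo homomorphisms and bounded functions. For $L\lhd G$ there is an \emph{inflation} map
$$H^n_b(G/L;E^L)\to H^n_b(G;E),$$
which is an isometric isomorphism if $L$ is amenable. Our general reference is \cite{Mo1}.

Bestvina and Fujiwara \cite[Theorem 12]{BF} proved that $\widetilde{QH}(G)$ is infinite dimensional for every subgroup $G$ of a mapping class group that is not virtually abelian. Hamenst\"adt \cite{Ha} obtained the same conclusion for $H^2_b(G;\ell^p(G))$, $1<p<\infty$, under a hypothesis that excludes products. For acylindrically hyperbolic groups, Bestvina, Bromberg and Fujiwara \cite{BBF} treated uniformly convex coefficients in degree two, and Frigerio, Pozzetti and Sisto \cite{FPS} treated real coefficients in degree three. Recently Monod and Zhou \cite{MZ} showed that $H^n_b(F_2;\R)$ is infinite dimensional for all $n\ge2$, and by \cite{FPS} this passes to acylindrically hyperbolic groups.

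For a general subgroup of a mapping class group the answer has to depend on the degree and on the coefficients. Indeed, Monod \cite{Mo2} showed that a direct product of $k$ groups has no bounded cohomology below degree $2k$ if the coefficients are a separable dual in which no factor has a nonzero fixed vector. Moreover, a reducible subgroup need not be close to a direct product. It is only a subdirect product, up to finite index and an amenable kernel. We give an answer that covers all subgroups and all degrees (Theorem \ref{main}). It uses only the following structure, which is found in every subgroup of a mapping class group in Section \ref{s:mcg}.

\begin{definition*}
A \emph{product structure} on a countable group $G$ consists of a normal subgroup $G_0$ of finite index and normal subgroups $P_1,\dots,P_k$ of $G_0$, $k\ge0$, permuted by conjugation in $G$, such that
\begin{itemize}
\item each $\Gamma_i=G_0/P_i$ is torsion-free and acylindrically hyperbolic,
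\item no $P_i$ contains another, and
\item $G_0\cap P_1\cap\dots\cap P_k$ is amenable.
\end{itemize}
\end{definition*}

Let $G_i$ be the normalizer of $P_i$ in $G$, and let $K_i$ be the kernel of its conjugation action on $\Gamma_i$. Since $\Gamma_i$ has trivial center, $K_i\cap G_0=P_i$. For $I\subset\{1,\dots,k\}$ put $P_I=G_0\cap\bigcap_{i\in I}P_i$ and $K_I=\bigcap_{i\in I}K_i$, and define
$$r(E)=\min\{\,|I| : I\ne\emptyset,\ E^{K_I}\neq0\,\},\qquad \min\emptyset=\infty.$$

\begin{definition*}
A class in $H^n_b(G;E)$ has \emph{width at most $s$} if its restriction to $G_0$ is a sum of classes inflated from the groups $G_0/P_I$ with $|I|\le s$. These classes form a subspace $W^n_s$.
\end{definition*}

Restriction to $G_0$ is injective, so for $n\geq1$ we have a filtration
$$0=W^n_0\subset W^n_1\subset\dots\subset W^n_k=H^n_b(G;E).$$
Recall that $V$ is \emph{Asplund} if its separable subspaces have separable duals. This holds if $E=V^*$ is reflexive or separable, and it implies that $V$ contains no isomorphic copy of $\ell^1$.

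\begin{thm}\label{general}
Let $G$ have a product structure, let $E=V^*$ be a dual module, and let $n,s\ge1$.
\begin{itemize}
\item[\rm(1)] Suppose that $V$ does not contain $\ell^1$ and that
$$r(E)\le s\le\min(k,n/2).$$
Then there is a bounded linear map $t\mapsto\alpha_t$ from $\ell^\infty$ to the exact classes in $W^n_s$ such that $\|\alpha_t+\alpha'\|\ge\|t\|$ for all $\alpha'\in W^n_{s-1}$.
\item[\rm(2)] If $V$ is Asplund, then $W^n_s=W^n_{s-1}$ for every $s$ outside this range.
\end{itemize}
\end{thm}

\begin{remark*}
The proof draws on the following earlier work.
\begin{itemize}
\item The cocycles in Section \ref{s:free} are higher-degree relatives of the counting functions of Brooks \cite{Br}, which were given vector values in \cite{BBF}. They are extended from free subgroups by means of \cite{FPS}.
\item Part (2) comes from a theorem on arbitrary subdirect products (Theorem \ref{span}). For direct products, its degree two case is the product formula of \cite{BM,MoS}, and the resulting vanishing is the theorem of \cite{Mo2}. We use double ergodicity as those papers do. The passage to subdirect products uses the convex splitting of \cite{MZ}.
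\end{itemize}
\end{remark*}

\section{Cocycles on the free group}\label{s:free}

Let $F=\langle x,y\rangle$ be free, let $V$ be an $F$--module not containing $\ell^1$, and let $\lambda\in V$ be a unit vector. An \emph{$n$--simplex} is an element of $F^{n+1}$, and a \emph{chain} is a finite real combination $c=\sum c_\sigma\sigma$ of simplices. Put $\|c\|_1=\sum|c_\sigma|$ and
$$\|c\|_\lambda=\sup_\beta\Big|\sum c_\sigma\langle\beta(\sigma),\lambda\rangle\Big|,$$
where $\beta$ ranges over equivariant $V^*$--valued cochains of norm at most $1$. Thus $\|c\|_\lambda\le\|c\|_1$, and for each simplex $\sigma$,
\begin{equation}\label{orbit}
\Big\|\sum_g c_g\,g\sigma\Big\|_\lambda=\Big\|\sum_g c_g\,g^{-1}\lambda\Big\|.
\end{equation}
The letter $\eps$ with a subscript denotes a uniformly random sign, independent of all other variables.

\begin{prop}\label{free}
Let $n\ge2$. There are a constant $C$, disjoint finite sets $\Pi_1,\Pi_2,\dots$ with union $\Pi$, and for each $\pi\in\Pi$ an $n$--chain $z_\pi$ and an alternating, not necessarily invariant, cocycle $\omega_\pi\colon F^{n+1}\to\R$, with the following properties.
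\begin{itemize}
\item[\rm(a)] $\sum_{\pi\in\Pi}\sum_{g\in F}|\omega_\pi(g\sigma)|\le C$ for all $\sigma$, and $\sum_{\pi\in\Pi_m}\|z_\pi\|_1\le C$ for all $m$.
\item[\rm(b)] $\sum_{\pi\in\Pi_m}\omega_\pi(gz_\pi)$ is $1$ for $g=1$ and $0$ for $g\ne1$. If $\pi$ and $\pi'$ lie in different sets $\Pi_m$, then $\omega_\pi(gz_{\pi'})=0$ for all $g$.
\item[\rm(c)] $\EE\,\|\sum_{\pi\in\Pi_m}\eps_\pi\,\partial z_\pi\|_\lambda\le C/m$.
\end{itemize}
\end{prop}

The hypothesis on $V$ enters only through the next lemma.

\begin{lemma}\label{pisier}
Let $X_1,X_2,\dots$ be random vectors, each with finitely many values, in the unit ball of a Banach space $U$ not containing $\ell^1$. For every $\delta>0$ there is a finitely supported probability measure $\mu$ on the indices with $\EE\|\sum\mu(i)\eps_iX_i\|\le\delta$.
\end{lemma}

\begin{proof}
Otherwise, by symmetry of the signs, the vectors $\eps_iX_i$ span a copy of $\ell^1$ in the Bochner space $L^2(U)$. Pisier \cite{Pi} proved that $L^2(U)$ contains $\ell^1$ only if $U$ does.
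\end{proof}

A \emph{letter} is a positive integer, and a word $w=(a_1,\dots,a_p)$ represents
$$g(w)=yx^{a_1}\cdots yx^{a_p}\in F.$$
When a word is understood, $g_p$ is the element represented by its first $p$ letters. In the Cayley tree of $F$, rooted at $1$, the \emph{depth} of a vertex is the number of $y$--edges between it and the root. Fix disjoint infinite sets of letters $\mathcal A_1,\mathcal A_2,\dots$. The objects indexed by $\Pi_m$ will use only letters from $\mathcal A_m$.

A coloring $\rho\colon F\to\{0,\dots,n\}$ defines a cochain $[\rho]$. Its value on $\sigma$ is the sign of $i\mapsto\rho(\sigma_i)$ if this map is a permutation, and is $0$ otherwise. It is a cocycle, since it is pulled back from an alternating $n$--cochain on a set of $n+1$ points.

\begin{proof}[Proof of Proposition \ref{free} for $n=2$]
We first construct, for each $j\geq1$ and in any infinite alphabet, a random word $(a_1,\dots,a_j)$ with finitely many values such that
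\begin{itemize}
\item[(i)] each letter can occur in only one position, and any two consecutive letters determine all earlier ones;
\item[(ii)] $\EE_\eps\|\EE_a\,\eps_{a_1}(g_i,g_{i+1})\|_\lambda\le1/m$ for $1\le i<j$.
\end{itemize}
The case $j=1$ is trivial. To pass from $j$ to $j+1$, take independent random words $w^1,w^2,\dots$ of length $j$ satisfying (i) and (ii), in disjoint alphabets, and leave infinitely many letters unused. Lemma \ref{pisier}, applied to $X_h=g(w^h)^{-1}\lambda$ with $\delta=1/m$, gives a measure $\mu$. Assign a new letter to each possible value of the tuple $(w^h)_{\mu(h)>0}$. Choose $h$ independently with law $\mu$, and let the new word be $w^h$ followed by the letter of the tuple.

The last letter gives the tuple and the letter before it gives $h$, so (i) holds. For $i<j$, (ii) follows by convexity. For $i=j$, condition on the tuple and use \eqref{orbit} and the choice of $\mu$. The signs that appear are independent, because the words $w^h$ have different first letters.

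Now take such a word of length $m+2$ in $\mathcal A_m$, and let $\Pi_m$ be the set of its possible first letters. Put
$$z=\frac1m\sum_{j=2}^{m+1}(g_0,g_j,g_{j+1}),\qquad z_\pi=\EE\,[\mathbf 1_{a_1=\pi}\,z].$$
Since $m\,\partial z=\sum_j(g_j,g_{j+1})+(g_0,g_2)-(g_0,g_{m+2})$, property (c) follows from (ii).

Let $w$ be a possible prefix of length $j$, where $2\le j\le m+1$. Project $F$ to the segment $[1,g(w)y]$. Let $\rho_w$ be $0$, $1$ or $2$ according as the projection has depth at most $j-2$, in $\{j-1,j\}$, or equal to $j+1$. Let $\omega_\pi$ be the sum of the $[\rho_w]$ over all such $w$ beginning with $\pi$.

Suppose that $\rho_w(g\sigma_i)=i$ for $i=0,1,2$. Then $[\sigma_0,\sigma_2]$ contains a path labeled $yx^{a_{j-1}}yx^{a_j}y$, and the median of $\sigma$ lies on one of its two runs of $x$'s. By (i) this leaves at most two possibilities for $(m,w,g)$, which proves (a). If $\sigma$ is a reordering of a simplex $(g_0,g_i,g_{i+1})$ of $z$, the same observation shows that $w$ is a prefix of the word defining $z$ and that $g=1$. Then $j=i$, and $[\rho_w]$ is $1$ on this simplex. This proves (b).
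\end{proof}

In higher degrees we use a tower of rooted trees, in which each branch of one tree describes a walk around a finite part of the previous tree. A vertex counts as its own ancestor and descendant, and $u\wedge u'$ is the last common ancestor of $u$ and $u'$.

\begin{definition*}
A \emph{scheme} is a rooted tree $\cS$ with no infinite branch, in which the children of each non-leaf $u$ are partitioned into nonempty finite ordered sets $C_0(u),C_1(u),\dots$. A \emph{realization} is a subtree containing the root, in which each vertex $u$ that is not a leaf of $\cS$ has exactly one set $C_{t(u)}(u)$ as its children. It is finite by K\"onig's lemma. Its \emph{tour} is the list of events ``enter $u$'' and ``leave $u$'' in depth-first order, numbered from $0$.
\end{definition*}

A sequence $t_0,t_1,\dots$ of nonnegative integers generates a realization and its tour step by step: if event $i$ enters a non-leaf $u$, set $t(u)=t_i$. The process stops, again by K\"onig's lemma. Event $p$ depends only on $t_0,\dots,t_{p-1}$.

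Fix $m$. The \emph{derived scheme} $\cS'$ has as vertices the sequences
$$w=((t_0,c_0),\dots,(t_{p-1},c_{p-1})),\qquad p\ge0,\quad c_i\in\{1,\dots,m^2\},$$
for which the tour generated by the $t_i$ has an event $p$. We say that $w$ \emph{carries} this event, and we write $\nu(w)\in\cS$ for the vertex that it enters or leaves. The $c_i$ are called \emph{coins}. The set $C_t(w)$ consists of the $m^2$ extensions of $w$ by a pair $(t,c)$, and these all carry the same event. Every branch of $\cS'$ carries the tour of a realization of $\cS$. In particular $\cS'$ has no infinite branch.

\begin{proof}[Proof of Proposition \ref{free} for $n\ge3$]
Fix $m$. Choose successively disjoint finite sets $A_1,A_2,\dots\subset\mathcal A_m$, with probability measures $\mu_p$, so that
\begin{equation}\label{letters}
\EE\Big|\sum_{a\in A_p}\mu_p(a)\eps_a\Big|\le\frac1m,\qquad
\EE\Big\|\sum_{a\in A_p}\mu_p(a)\eps_a\,g(w,a)^{-1}\lambda\Big\|\le\frac1m
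\end{equation}
for all $w\in A_1\times\dots\times A_{p-1}$. This is possible by Lemma \ref{pisier}, applied in the sum of $\R$ and finitely many copies of $V$.

\medskip
\textbf{The trees.} Let $\cS_2$ be the scheme whose leaves are at distance $m+1$ from the root and in which each $C_t(u)$ is labeled bijectively by $A_1\times\dots\times A_{t-1}$ (one point if $t\le1$). Put $\cS_l=\cS_{l-1}'$ for $3\le l<n$. The sequence $t_i=i$ generates a realization $T_{n-1}$ of $\cS_{n-1}$, with events $0,\dots,L$. Let $\cS_n$ be the tree of words in $A_1\times\dots\times A_p$, $0\le p\le L$. A word $w$ of length $p$ carries event $p$, which defines $\nu(w)$, and we put $t(w)=p$.

We choose random branches $\beta_l\subset\cS_l$ as follows.
\begin{itemize}
\item $\beta_n$ is given by independent letters $a_1,\dots,a_L$ with laws $\mu_1,\dots,\mu_L$.
\item For $l=n-1,\dots,3$, the branch $\beta_l$ of $T_l$ is selected by its own sequence of independent uniform coins. It carries the tour of a realization $T_{l-1}$ of $\cS_{l-1}$.
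\item $\beta_2=(b_0,\dots,b_{m+1})$ is the branch of $T_2$ in which $b_{j+1}$ has the label $(a_1,\dots,a_{t(b_j)-1})$.
\end{itemize}
For $u\in T_{l-1}$ let $u^-$ and $u^+$ be the vertices of $\beta_l$ that enter and leave $u$. Then $t(u)=t(u^-)$ for non-leaves, and we take this as the definition of $t$ on leaves. The function $t$ increases strictly along branches. On $T_l$ it depends only on $\beta_{l+1},\dots,\beta_{n-1}$, and not on the letters. Put $b^2_j=b_j$ and $t_{j,2}=t(b_j)$, and for $3\le l\le n$ put
$$b_j^l=(b_j^{l-1})^-,\qquad t_{j,l}=t\big((b_j^{l-1})^+\big),\qquad e_l=(b_{m+1}^{l-1})^+.$$
Let $\Pi_m$ be the set of possible values of $\pi=(e_3,\dots,e_n)$, and write $q=t_{m+1,n}$ for the length of the word $e_n$. The tuple $\pi$ determines all $b^l_j$. Indeed $b_{m+1}=\nu(e_3)$, and $b_j^l$ is the ancestor of $e_l$ that enters $b_j^{l-1}$.

\medskip
\textbf{The chains.} Consider the abstract chains
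$$Z=\frac1m\sum_{j=1}^m(0,j,j+1),\qquad\Delta=(2,3,\dots,n).$$
Let $z$ be the image of the shuffle product $Z\times\Delta$ under $(j,l)\mapsto g_{t_{j,l}}$. Let $z_\pi$ be the expectation of $z$ times the indicator of the value $\pi$. Then $\sum\|z_\pi\|_1\le\binom n2$.

\medskip
\textbf{The cocycles.} Fix $\pi$ and $1\le j\le m$. We define colorings $\rho^l\colon\cS_l\to\{0,\dots,l\}$. Let $\rho^2$ be $2$ on the descendants of $b_{j+1}$, $1$ on the other descendants of $b_j$, and $0$ elsewhere. For $l\ge3$ and $w\in\cS_l$, let $\bar w=w$ if $w$ descends from $e_l$, and $\bar w=w\wedge e_l$ otherwise. Put
$$\rho^l(w)=\begin{cases}l&\text{if a proper ancestor of $\bar w$ leaves $b_j^{l-1}$,}\\ \rho^{l-1}(\nu(\bar w))&\text{otherwise.}\end{cases}$$
By induction, $\rho^l$ is nonzero exactly on the descendants of $b^l_j$. For $l\geq 3$, every vertex of color $l$ descends from $e_l$.

The color of an ancestor or descendant of $e_n$ depends only on its length, so we may speak of the color of a length. The lengths of color $0$ are those less than $t_{j,2}$, the lengths of color $n$ are those greater than $t_{j,n}$, and $t_{j,2}\le q\le t_{j,n}$. Let $X$ be the subtree of the Cayley tree spanned by $g(\cS_n)$. Let $X_\pi\subset X$ be spanned by the images of the ancestors and descendants of $e_n$. Define $\rho_{\pi,j}$ on $F$ by projecting to $X_\pi$ and taking the color of the depth. Finally, put $\omega_\pi=\sum_{j=1}^m[\rho_{\pi,j}]$.

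\medskip
\textbf{Claim 1.} \emph{Given $\sigma$, at most $2^{n^2}$ quadruples $(m,\pi,j,g)$ satisfy $\rho_{\pi,j}(g\sigma_i)=i$ for all $i$.}

Let $v_i$ be the projection of $g\sigma_i$ to $X_\pi$. The $v_i$ are distinct. Since $X_\pi$ does not branch at depths up to $q$, the vertex $v_0$ is an ancestor of the others. Hence for $0<i<n$ the median of $g\sigma_0,g\sigma_i,g\sigma_n$ is $v_i\wedge v_n$, and its depth is strictly between those of $v_0$ and $v_n$.

The run of $x$'s on $[\sigma_0,\sigma_n]$ through the median of $\sigma_0,\sigma_1,\sigma_n$ is therefore a complete letter. It lies in exactly one of the sets $A_p$, for exactly one $m$. So $\sigma$ determines $m$, and it determines a consecutive numbering of the $y$--edges of $[\sigma_0,\sigma_n]$ that agrees with depth on $g^{-1}[v_0,v_n]$. The letters $a_p$ of $e_n$ with $t_{j,2}\le p\le q$ can be read from this numbered path. Also $\pi$ determines $g$, because $g$ takes the $y$--edge numbered $q$ to the last $y$--edge of $[1,g(e_n)]$.

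For $0<i<n$ there are at most two possibilities for the depth of $v_i$. Either $v_i=v_i\wedge v_n$, whose depth is known, or $X_\pi$ branches at $v_i\wedge v_n$. In the second case $X_\pi$ agrees with $X$ beyond this point. Then $v_i$ is the last point of $[v_i\wedge v_n,g\sigma_i]$ in $X$, and we find its depth by comparing the labels on $[\sigma_0,\sigma_i]$ with the sets $A_p$. Applying $\nu$ to these depths gives vertices $w^{n-1}_i\in\cS_{n-1}$ of color $i$, for $1\le i\le n-1$.

Suppose that $l\ge3$ and that we know vertices $w^l_i\in\cS_l$ of color $i$, for $1\le i\le l$. Since $w_l^l$ descends from $e_l$, each $\bar w^l_i$ is either $w^l_i$ or $w^l_i\wedge w^l_l$. After choosing between these we know the vertices $w_i^{l-1}=\nu(\bar w_i^l)$ of color $i$, for $i<l$. So fewer than $n^2$ binary choices determine all the $w_i^l$.

It remains to recover $\pi$ and $j$. We have $b_j=w^2_1\wedge w^2_2$, and $b_{j+1}$ is its child towards $w^2_2$. The label of $b_{j+1}$ supplies the letters $a_p$ with $p<t_{j,2}$. Whenever $b_d$ is known, so are $b_d^3,\dots,b_d^{n-1}$, since $b_d^l$ is the ancestor of $w_l^l$ that enters $b_d^{l-1}$. This gives $t(b_d)$, and the letters then give $b_{d+1}$. In this way we reach $b_{m+1}$. For $l<n$, the vertex $e_l$ is the ancestor of $w^l_l$ that leaves $b_{m+1}^{l-1}$. Lastly $b^{n-1}_{m+1}$ gives $q$, and so $e_n$. This proves Claim 1, and (a) follows.

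\medskip
\textbf{Claim 2.} \emph{Property {\rm(b)} holds, after replacing $z$ by $-z$ if necessary.}

Let $\sigma$ be a reordering of a simplex of $z_{\pi'}$, and suppose that $\rho_{\pi,j}(g\sigma_i)=i$ for all $i$. The letter found in Claim 1 shows that $\pi$ and $\pi'$ belong to the same $\Pi_m$. It also shows that the numbering on $[\sigma_0,\sigma_n]$ is the numbering by depth. If $\pi=\pi'$, then $g$ fixes an edge, so $g=1$.

For $u\in\beta_{l-1}$ we have $\rho^l(u^-)=\rho^{l-1}(u)$. It follows that $\rho_{\pi,j}$ gives $g_{t_{i,l}}$ the color $1$ if $i=j$ and the color $2$ if $i>j$. If $i<j$, the color is $0$ for $l=2$ and is $l$ for $l\ge3$. So exactly one simplex of $Z\times\Delta$ receives all colors, namely
$$\big((0,2),\dots,(0,n),(j,n),(j+1,n)\big).$$
It contributes $\pm1/m$, with a sign that depends only on $n$. Summing over $j$ proves the claim.

\medskip
\textbf{Claim 3.} \emph{Property {\rm(c)} holds.}

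We have $\partial(Z\times\Delta)=\partial Z\times\Delta+Z\times\partial\Delta$ and
$$m\,\partial Z=\sum_{j=1}^m(j,j+1)+(0,1)-(0,m+1).$$
The last two edges contribute $O(1/m)$ in the norm $\|\cdot\|_1$. The remaining faces have bounded total weight. It therefore suffices to show, for the random image $\tau$ of each of them, that
\begin{equation}\label{face}
\EE_\eps\big\|\EE\,[\eps_\pi\tau]\big\|_\lambda\le1/m,
\end{equation}
where the inner expectation is over letters and coins. In each case we single out one letter or coin, whose position does not depend on its own value, and condition on all the others. Different values of this variable will give different values of $\pi$, and hence independent signs.

\emph{The face lies in $(j,j+1)\times\Delta$ with $j\geq 1$.} Vary $a_p$, where $p=t_{j,2}\le q$. This changes neither $b_0,\dots,b_{j+1}$ nor the depths of the vertices of $\tau$, and these depths are at least $p$. So $\tau=g_p\tau'$ with $\tau'$ fixed, and \eqref{face} follows from \eqref{orbit} and \eqref{letters}.

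\emph{The face omits the vertex $2$ of $\Delta$.} Argue in the same way with $p=t_{m+1,2}$. The branch $\beta_2$ does not depend on $a_p$. For $l\ge3$ we have $t_{i,l}\ge p$, because $(b_i^{l-1})^+$ descends from $b_{m+1}^l$.

\emph{The face omits the vertex $n$.} Vary $a_q$. The depths of the vertices of $\tau$ are times at which vertices of $\beta_{n-1}$ are entered, so they are less than $q$. Neither $\beta_2$ nor $\tau$ changes, and we apply the first inequality in \eqref{letters}.

\emph{The face omits a vertex $l$ with $3\le l<n$.} Vary the last coin of $e_l$. The branches $\beta_{l+1},\dots,\beta_n$ and the proper ancestors of $e_l$ do not change. Every vertex of $\beta_{l-1}$ is entered at such an ancestor, so $\beta_{l-1},\dots,\beta_2$ do not change either. For $l'<l$ the number $t_{i,l'}$ is a value of $t$ on $\beta_{l-1}$. For $l'>l$ it is determined by $b_i^l$ and $\beta_{l+1},\dots,\beta_n$. Thus $\tau$ is fixed while $e_l$ runs through $m^2$ siblings. The mean of $m^2$ independent signs has expected absolute value at most $1/m$, which gives \eqref{face}.
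\end{proof}

\section{Proof of Theorem \ref{general}(1)}

Let $\Gamma$ be a countable torsion-free group acting acylindrically and nonelementarily on a hyperbolic graph with basepoint $o$. Every nontrivial normal subgroup of $\Gamma$ acts nonelementarily \cite[Lemma 7.1]{Os}, and so has trivial centralizer. A \emph{Schottky} subgroup is a finitely generated free subgroup whose orbit map is a quasi-isometric embedding. A family of subgroups $Q_i$ is \emph{malnormal} if $Q_i\cap\gamma Q_j\gamma^{-1}\ne1$ implies $i=j$ and $\gamma\in Q_i$.

We use two results on hyperbolically embedded subgroups.
\begin{itemize}
\item \cite[Theorem 4.42]{DGO} A finite family of Schottky subgroups $Q_i$ is hyperbolically embedded if for every $\kappa$ the diameter of $Q_io\cap N_\kappa(\gamma Q_jo)$ is uniformly bounded, apart from the case $i=j$, $\gamma\in Q_i$.
\item \cite[Corollary 2]{FPS} Suppose that exact bounded classes of degree $n\ge2$, with coefficients in a $\Gamma$--module, are given on the members of a finite hyperbolically embedded family. Then they are the restrictions of one exact class on $\Gamma$.
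\end{itemize}
The following consequence of acylindricity is standard.

\begin{lemma}\label{schottky}
If $Q$ and $Q'$ are Schottky, then every group $Q\cap\gamma Q'\gamma^{-1}$ is finitely generated, and it is trivial for $\gamma$ outside finitely many double cosets $Q\gamma Q'$. A finite malnormal family of Schottky subgroups is hyperbolically embedded.
\end{lemma}

\begin{proof}
Take a segment in the Cayley tree of $Q$ whose endpoints map into $N_\kappa(\gamma Q'o)$. Except for end pieces of length depending on $\kappa$, it maps into $N_{\kappa_0}(\gamma Q'o)$, where $\kappa_0$ depends only on $Q$ and $Q'$. Let $q$ and $qu$ be vertices of the middle part, with $u$ of a fixed large length. Let $\gamma q'o$ and $\gamma q'u'o$ be $\kappa_0$--close to their images. There are finitely many possibilities for $(u,u')$. The element $q^{-1}\gamma q'$ takes $o$ and $u'o$ to within $\kappa_0$ of $o$ and $uo$. By acylindricity it lies in a finite set $\Sigma$ that is independent of $\gamma$.

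The elements $q\in Q$ with $q^{-1}\gamma\in\Sigma Q'$ form at most $|\Sigma|$ orbits under $D=Q\cap\gamma Q'\gamma^{-1}$. So a long segment forces $D\ne1$, which gives the last assertion. If $D\neq1$, then every vertex on the axis of a nontrivial element of $D$ is such a $q$. Hence $\gamma\in Q\Sigma Q'$, and $D$ acts cocompactly on its minimal subtree.
\end{proof}

The next lemma will prevent cancellation when we pass from $G_0$ to $G$. The larger group in it is not assumed to act on the graph.

\begin{lemma}\label{malnormal}
Let $\Gamma$ be normal of finite index in $\hat\Gamma$, with trivial centralizer, and let $1\ne N\le\Gamma$ be normal in $\hat\Gamma$. For every $d\ge2$ there is a free subgroup of $N$ of rank $d$ that is malnormal in $\hat\Gamma$ and whose $\hat\Gamma$--conjugates are all Schottky.
\end{lemma}

\begin{proof}
A long nonelementary random walk is loxodromic with probability close to $1$ \cite{MT}. Applying this to finitely many actions of $N$ at once, we find $f\in N$ whose $\hat\Gamma$--conjugates are all loxodromic. Let $Z(f)\le\hat\Gamma$ consist of the elements that commute with a positive power of $f$. It meets $\Gamma$ in a cyclic group. So $Z(f)\cap Z(f')$ meets $\Gamma$ trivially, and is finite, when $f'$ is a conjugate having no common power with $f$.

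The intersection of the groups $Z(f')$ over all $\Gamma$--conjugates $f'$ of $f$ is normalized by $\Gamma$ and meets $\Gamma$ trivially. It therefore centralizes $\Gamma$ and is trivial. Hence there are finitely many conjugates $f_i$, no two with a common power, such that $\bigcap Z(f_i)=1$. High powers of them generate a nonabelian free group $Q\le N$ whose $\hat\Gamma$--conjugates are Schottky.

By Lemma \ref{schottky}, the elements $h\in\hat\Gamma$ with $Q\cap hQh^{-1}\ne1$ lie in finitely many double cosets of $Q$. So $Q$ has finite index in its commensurator $\hat Q\le\hat\Gamma$. A finite normal subgroup of $\hat Q$ lies in every $Z(f_i)$ and is trivial. The intersections $Q\cap hQh^{-1}$ of infinite index in $Q$ are conjugate in $Q$ to finitely many finitely generated subgroups $B_1,\dots,B_c$.

Let $F'$ be generated by $d$ independent long simple random walks on $Q$. With probability close to $1$, it is free of rank $d$ and malnormal in $\hat Q$, by Maher and Sisto \cite[Theorem 5]{MaS}. That theorem requires $Q$ to contain a generator of a maximal virtually cyclic subgroup of $\hat Q$. Such an element exists by \cite[Theorem 1]{MaS}: a long lazy random walk on $\hat Q$ gives such a generator with probability close to $1$, and it lies in $Q$ with probability bounded below.

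Since $B_i$ has infinite index, some reduced word cannot be read in its core graph. With probability close to $1$, the generators of $F'$ have small cancellation and contain these $c$ words in their middle thirds. Then $F'$ meets every $Q$--conjugate of every $B_i$ trivially. If $h\notin\hat Q$, one of the groups $Q\cap h^{\pm1}Qh^{\mp1}$ has infinite index in $Q$, so $F'\cap hF'h^{-1}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}(1)]
We may divide $G$ by the amenable normal subgroup $A=\bigcap P_i$ and replace $E$ by $E^A$. The new predual is a quotient of $V$. It does not contain $\ell^1$, because an $\ell^1$--basis lifts. So assume that $A=1$.

Let $N_i=G_0\cap\bigcap_{l\ne i}P_l$. The $N_i$ generate their direct product, $N_i$ embeds in $\Gamma_i$, and $K_i$ centralizes $N_i$. For $l\ne i$ the image of $P_l$ in $\Gamma_i$ is a nontrivial normal subgroup. An iterated commutator of these images is nontrivial, so $N_i\neq1$.

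In each $G$--orbit of indices choose one index $j$, and apply Lemma \ref{malnormal} to $N_j\le\Gamma_j\lhd G_j/K_j$ with $d=2k$. Split the resulting group into free factors of rank $2$. Conjugating a different factor into each $N_i$ of the orbit, we obtain subgroups $F_i\le N_i$. Now fix $i$, and consider the subgroups $gF_lg^{-1}$ that lie in $N_i$, where $l$ is arbitrary and $g$ runs over representatives of $G/G_0K_l$. Their images in $\Gamma_i$ form a finite malnormal family $\mathcal F_i$ of Schottky subgroups, and we may assume that it contains $F_i$. It is hyperbolically embedded by Lemma \ref{schottky}.

Since $r(E)\le s\le k$, there is a set of $s$ indices, say $I=\{1,\dots,s\}$, with $E^{K_I}\ne0$. Choose $v\in E^{K_I}$ and a unit vector $\lambda\in V$ with $\langle v,\lambda\rangle=1$. Write $n=n_1+\dots+n_s$ with all $n_i\ge2$. Apply Proposition \ref{free} to $F_i$ in degree $n_i$, and call the index sets $\Pi^i=\bigsqcup_m\Pi^i_m$. By (a),
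$$\Omega_i(\sigma)=\sum_{g\in F_i}\sum_{\pi\in\Pi^i}\omega_\pi(g^{-1}\sigma)\,\delta_{(g,\pi)}$$
is a bounded equivariant cocycle on $F_i$ with values in $\ell^1(\Gamma_i\times\Pi^i)$. It is exact because $F_i$ is free. Extend its class to an exact class $\gamma_i$ on $\Gamma_i$ that is zero on the other members of $\mathcal F_i$.

The group $H=\bigcap_{i\in I}G_0K_i$ maps to $\prod_{i\in I}\Gamma_i$ with kernel $K_I$. Pull the $\gamma_i$ back to $H$ and take their cup product, which has coefficients in $\ell^1(\prod\Gamma_i\times\prod\Pi^i)$. Given $t\in\ell^\infty$, and signs to be fixed below, map this module to $E$ by
$$\delta_{(\bar h,\pi_1,\dots,\pi_s)}\mapsto t_m\,\eps_{\pi_1}\cdots\eps_{\pi_s}\,hv$$
if $\bar h$ is the image of $h\in H$ and $\pi_i\in\Pi^i_m$ for all $i$. Send all other basis vectors to $0$. This map is bounded and $H$--equivariant, so we obtain an exact class on $H$. Let $\alpha_t$ be its transfer to $G$. It is exact, has width at most $s$, and depends linearly and boundedly on $t$.

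We restrict $\alpha_t$ to $\mathbf F=F_1\times\dots\times F_s\le G_0$. The result is a sum with one term for each coset $Hg$. If $g\notin H$, then $g\notin G_0K_i$ for some $i\in I$. The image of $g\mathbf Fg^{-1}$ in $\Gamma_i$ is then trivial or conjugate to a member of $\mathcal F_i$ other than $F_i$, so this term is zero. Hence $\alpha_t|_{\mathbf F}$ is represented by the image $\Omega_t$ of the cross product $\Omega_1\times\dots\times\Omega_s$.

Let $\mathbf z_m$ be the shuffle product of the $s$ chains $\sum_{\pi\in\Pi^i_m}\eps_\pi z_\pi$. Its norm $\|\mathbf z_m\|_1$ is bounded independently of $m$. The $F_i$ commute, so \eqref{orbit} bounds the $\lambda$--norm of a shuffle product by a constant times the $\lambda$--norm of any one factor times the $\ell^1$--norms of the others. By (c), $\EE\|\partial\mathbf z_m\|_\lambda=O(1/m)$. By (b), $\langle\Omega_t(\mathbf z_m),\lambda\rangle=t_m\Phi_m$, where
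$$\Phi_m=\sum_{h=(h_1,\dots,h_s)\in\mathbf F}\langle hv,\lambda\rangle\prod_{i=1}^s\ \sum_{\pi,\pi'\in\Pi_m^i}\eps_\pi\eps_{\pi'}\,\omega_\pi(h_i^{-1}z_{\pi'}).$$
The $\Phi_m$ are uniformly bounded by (a), and $\EE\Phi_m=1$ by (b). So $\Phi_m\ge\frac12$ with probability bounded below. By Markov's inequality we can fix the signs so that $\Phi_m\ge\frac12$ for all $m$ and $\|\partial\mathbf z_m\|_\lambda\to0$.

Let $f$ be a cocycle representing $\alpha_t+\alpha'$, with $\alpha'\in W^n_{s-1}$. On $\mathbf F$ it is the sum of $\Omega_t$, the coboundary of a bounded equivariant cochain $\beta$, and alternating cocycles inflated from groups $G_0/P_J$ with $|J|<s$. Each such $P_J$ contains some $F_i$ with $i\in I$, so these last cocycles vanish on $\mathbf z_m$. Therefore
$$\tfrac12|t_m|\le\|f\|\,\|\mathbf z_m\|_1+\|\beta\|\,\|\partial\mathbf z_m\|_\lambda.$$
It follows that $\|\alpha_t+\alpha'\|\ge c\limsup|t_m|$ for a constant $c>0$. To finish, embed $\ell^\infty$ in itself by repeating each coordinate infinitely often, and rescale.
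\end{proof}

\section{Subdirect products}

No hyperbolicity is needed for the following theorem.

\begin{thm}\label{span}
Let $P_1,\dots,P_k$ be normal subgroups of a countable group $H$ with amenable intersection, and put $P_I=H\cap\bigcap_{i\in I}P_i$. Let $E$ be the dual of an Asplund module. Then $H^n_b(H;E)$ is spanned by the classes inflated from the groups $H/P_I$ with $2|I|\le n$.
\end{thm}

Following \cite{Mo2}, call the dual $E$ of a separable module \emph{semi-separable} if it has an injective, weak$^*$ continuous, equivariant linear map to a separable dual module $U$. This property passes to weak$^*$ closed submodules. It also passes to $L^\infty(\Omega;E)$, for a standard probability space $\Omega$ with trivial action, since that module maps injectively to $L^2(\Omega;U)$.

Every countable group $L$ has an amenable standard $L$--space $B$ such that all equivariant measurable maps from $B^2$ to separable dual modules are essentially constant \cite{BM,Ka}. The same then holds for semi-separable modules. In particular, a nonempty weak$^*$ compact convex invariant subset of such a module contains a fixed vector, because by amenability it receives an equivariant map from $B$.

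In the next three lemmas $E$ is semi-separable. For $L\lhd H$, write $U_L\subset H^n_b(H;E)$ for the image of inflation from $H/L$.

\begin{lemma}\label{proj}
Inflation from $H/L$ is injective, and there is a projection onto $U_L$ that takes $U_{L'}$ into $U_{LL'}$ for every $L'\lhd H$. In particular $U_L\cap U_{L'}=U_{LL'}$.
\end{lemma}

\begin{proof}
We adapt the deflation map of Monod and Zhou. Let $\cM(H)$ be the convolution semigroup of means on $H$. It acts on $E$ by weak$^*$ integration. By \cite[Theorem 2.1 and its proof]{MZ}, there is an idempotent $e\in\cM(L)$ with $e\cM(L)e=\{e\}$, and $gL\mapsto ege$ is a well-defined homomorphism $H/L\to\cM(H)$.

For $v\in E$, the compact convex set $\cM(L)ev$ contains an $L$--fixed vector $\mu ev$. Then $ev=e\mu ev=\mu ev$, so $e$ projects $E$ onto $E^L$. For an inhomogeneous bounded cochain $f$ put
$$f'(g_1,\dots,g_n)=e\cdot\int\!\cdots\!\int f(h_1,\dots,h_n)\,d(eg_ne)(h_n)\cdots d(eg_1e)(h_1).$$
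This is a cochain on $H/L$ with values in $E^L$. The map $f\mapsto f'$ commutes with the first term of the differential because $e(ege)v=gev$, and with the other terms because $g\mapsto ege$ is a homomorphism. It is a left inverse of inflation.

Suppose that $f$ is inflated from $H/L'$. Then $f'$ has values in $E^{L'}$. It depends only on the cosets $g_iL'$, since the images of the means $eg_ie$ in $\cM(H/L')$ do. So $f'$ is inflated from $H/LL'$.
\end{proof}

Let $\cL=(L_1,\dots,L_c)$ be a family of normal subgroups of $H$. For $T\subset\{1,\dots,c\}$ let $L_T$ be the product of the $L_i$ with $i\in T$. The complexes $C^*_b(H/L_T;E^{L_T})$ form a commutative cube under inflation. Let $Q(H,\cL;E)$ be its total complex, with $C_b^q(H/L_T;E^{L_T})$ placed in degree $q-|T|$.

\begin{lemma}\label{cube}
The cohomology of $Q(H,\cL;E)$ in degree $n$ is $H^n_b(H;E)/\sum_iU_{L_i}$.
\end{lemma}

\begin{proof}
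Take cohomology at each vertex of the cube first. By Lemma \ref{proj} we obtain the complexes
$$\cdots\to\bigoplus_{i<j}U_{L_i}\cap U_{L_j}\to\bigoplus_iU_{L_i}\to H^n_b(H;E).$$
It suffices to show that they are exact except at the right end. Such a complex is the cone of an inclusion. The source is the complex of the subspaces $U_{L_i}\cap U_{L_c}$, $i<c$, of $U_{L_c}$, and the target is the complex of the subspaces $U_{L_i}$, $i<c$, of $H^n_b(H;E)$. The projection onto $U_{L_c}$ splits this inclusion, so the assertion follows by induction on $c$.
\end{proof}

\begin{lemma}\label{up}
Let $J\lhd H$ contain all members of $\cL$. If $Q(J,\cL;E)$ is exact in degrees less than $d$, then so is $Q(H,\cL;E)$.
\end{lemma}

\begin{proof}
The complex $D_T=\ell^\infty((H/L_T)^{*+1};E^{L_T})^J$ consists of $H/J$--modules and computes $H^*_b(J/L_T;E^{L_T})$. The Hochschild--Serre double complex $C^*_b(H/J;D_T)$ computes $H^*_b(H/L_T;E^{L_T})$; see \cite[Section 12]{Mo1}. Both identifications come from chain maps that are natural in $T$.

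The total complex $D$ of the cube $(D_T)$ is therefore exact in degrees less than $d$. By the open mapping theorem, so is $C^p_b(H/J;D)=\ell^\infty((H/J)^p;D)$ for each $p\ge0$. Hence so is the total complex of $C^*_b(H/J;D)$, which has the same cohomology as $Q(H,\cL;E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{span}]
We may assume that the intersection of the $P_i$ is trivial. We first show, by induction on $k$, that for all semi-separable $E$ and all $s\ge0$,
\begin{equation}\label{ind}
Q\big(H,(P_I)_{|I|<s};E\big)\text{ is exact in degrees less than }2s.
\end{equation}
This is clear if $s=0$. It is also clear if $k=0$, since then $H$ is trivial.

Otherwise let $K=P_k$ and $L=P_{\{1,\dots,k-1\}}$. They generate a normal subgroup $J=K\times L$. Let $\mathcal K$ be the family of subgroups $K\cap P_I$, for $I\subset\{1,\dots,k-1\}$ with $|I|<s-1$. Take an $L$--space $B$ as above, and let
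$$E^q=L^\infty_{\rm alt}(B^{q+1};E)^L.$$
These are semi-separable $K$--modules, with $E^0=E^L$ and $E^1=0$.

For $K'\lhd K$, the double complex $C^*_b(K/K';(E^*)^{K'})$ computes $H^*_b(J/K';E^{K'})$, because $B$ is amenable. The comparison map is the Poisson transform followed by the cross product, so it is natural in $K'$. On the row $q=0$ it is inflation from $J/K'L$. Therefore $Q(J,\mathcal K\cup\{L\};E)$ has the same cohomology as the total complex of
$$Q(K,\mathcal K;E^2)\to Q(K,\mathcal K;E^3)\to\cdots,$$
where the term with $E^q$ is shifted up by $q$. By induction each $Q(K,\mathcal K;E^q)$ is exact in degrees less than $2s-2$. So the total complex is exact in degrees less than $2s$.

By Lemmas \ref{up} and \ref{cube}, for $n<2s$ the space $H^n_b(H;E)$ is spanned by $U_L$ and the spaces $U_{P_I}$ with $k\in I$ and $|I|<s$. By induction applied to $H/L$, the space $U_L$ is spanned by the $U_{P_I}$ with $k\notin I$ and $|I|<s$. This proves \eqref{ind}. Taking $s=\lfloor n/2\rfloor+1$ gives the conclusion of the theorem for semi-separable $E$.

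Now let $E=V^*$ with $V$ Asplund, and let $f$ be a bounded cocycle. For each separable submodule $V_0\subset V$, the image of $f$ in $V_0^*$ can be written as $d\beta+\sum_{2|I|\le n}f_I$, where $f_I$ is a cocycle inflated from $H/P_I$. The infimum of $\|\beta\|+\sum\|f_I\|$ increases with $V_0$. It is bounded, since any countable family of separable submodules lies in a single one. Choose uniformly bounded decompositions, and take their limit, pointwise on $V$, along a cofinal ultrafilter on the directed set of all $V_0$. The limit is the required decomposition of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}(2)]
If $s>k$ there is nothing to prove. If $s>n/2$, then Theorem \ref{span}, applied to $G_0$, shows that $W^n_{s-1}=H^n_b(G;E)$.

Suppose that $s<r(E)$. Let $f$ be a cocycle on $G_0$ inflated from $G_0/P_I$, where $1\le|I|\le s$. The group $K_I$ centralizes $G_0/P_I$, so it acts on $f$ only through the values. The average of $f$ over the finite group $K_I/P_I$ thus has values in $E^{K_I}=0$. Hence averaging over $G/G_0$ kills the class of $f$. This averaging fixes every class restricted from $G$, so $W_s^n=0$.
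\end{proof}

\section{Mapping class groups}\label{s:mcg}

Let $S$ be an orientable surface of finite type. We may assume that $\chi(S)<0$, because the other mapping class groups are finite or isomorphic to that of the punctured torus. Given $G\le\MCG(S)$, let $G_0$ consist of the elements that fix every puncture and act trivially on $H_1(S;\Z/3)$.

We recall the structure theory of Ivanov \cite{Iv}. The canonical reduction system of $G_0$ is $G$--invariant, and $G_0$ preserves each complementary component $Y$. The image of $G_0$ in $\MCG(Y)$ is torsion-free. It is either cyclic (possibly trivial) or contains two independent pseudo-Anosov classes, and in the second case we call $Y$ \emph{active}. The elements that restrict trivially to all components form an abelian group of multitwists.

Let $P_1,\dots,P_k$ be the distinct minimal members of the set of kernels of the maps $G_0\to\MCG(Y)$, with $Y$ active. Define $K_I$, $r(E)$ and $W^n_s$ from these as in the introduction. This is our main theorem.

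\begin{thm}\label{main}
Let $G$ be any subgroup of $\MCG(S)$. Let $E$ be the dual of an Asplund $G$--module, for instance a reflexive module or a separable dual module, and let $n\ge1$.
\begin{itemize}
\item If $n<2r(E)$, then $H^n_b(G;E)=0$.
\item If $n\ge2r(E)$, then $H^n_b(G;E)$ contains an isomorphic copy of $\ell^\infty$ consisting of exact classes.
\end{itemize}
More precisely, $W^n_s/W^n_{s-1}$ is infinite dimensional for $r(E)\le s\le\min(k,n/2)$ and is zero for all other $s\geq1$. The nonvanishing assertions hold for the dual of any module that does not contain $\ell^1$.
\end{thm}

\begin{proof}
We check that $G_0$ and the $P_i$ form a product structure. The group $G$ permutes the $P_i$, and none contains another. Their intersection acts trivially on every active component, so it is solvable. For active $Y$, the image of $G_0$ acts nonelementarily and acylindrically on the curve graph of $Y$, by Bowditch \cite{Bo}. If $Y$ is a punctured torus or a four-punctured sphere, we use instead that this image is a nonabelian free group. Now apply Theorem \ref{general}, and note that $r(E)\le k$ whenever $r(E)$ is finite.
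\end{proof}

Solvable subgroups of $\MCG(S)$ are virtually abelian \cite{BLM}. So $k\ge1$, and $r(\R)=1$, exactly when $G$ is not virtually abelian. The theorem of Bestvina and Fujiwara is thus the case $E=\R$, $n=2$, $s=1$. For real coefficients Theorem \ref{main} also says that each width from $1$ to $\min(k,\lfloor n/2\rfloor)$ contributes infinitely many dimensions in degree $n$, and that no larger width is needed. In particular, on $G_0$ every class of degree two or three is a sum of classes pulled back from single components.

\begin{cor}
Let $G\le\MCG(S)$ be infinite, with no infinite amenable normal subgroup, and let $1\le p<\infty$. Then $H^n_b(G;\ell^p(G))$ is zero for $n<2k$ and infinite dimensional for $n\ge2k$.
\end{cor}

\begin{proof}
The module $\ell^p(G)$ is a separable dual, and a subgroup fixes a nonzero vector in it if and only if the subgroup is finite. The hypothesis gives $k\geq1$. The intersection of all the $K_i$ is amenable and normal, hence finite. If $I$ omits an index $i$, then $P_I$ has infinite image in $\Gamma_i$, as we saw in the proof of Theorem \ref{general}(1). So $r(\ell^p(G))=k$.
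\end{proof}

\begin{remark*}
The hypotheses for nonvanishing cannot be dropped. The module $\ell^\infty(G)=\ell^1(G)^*$ has invariant vectors but no bounded cohomology in positive degrees \cite{Mo1}. For modules that are not dual, separability is not enough, since $H^2_b(F_2;c_0(F_2))=0$ \cite{BBF}.
\end{remark*}

\begin{remark*}
In the vanishing assertion, the Asplund condition cannot be weakened to the absence of $\ell^1$. Let $V$ be the completion of the finitely supported antisymmetric functions on the oriented edges of the Cayley tree of $F_2$, in the norm
$$\|f\|^2=\sup\sum_i\Big|\sum_{e\in J_i}f(e)\Big|^2.$$
Here the supremum is over families of edge-disjoint oriented segments $J_i$. Cutting each segment at its point nearest to $1$ shows that $V$ is isomorphic to a James tree space, so it does not contain $\ell^1$ \cite{Ja}. Summation over $[g,h]$ is a bounded $1$--cocycle with values in $V^*$. As a function on edges, a primitive would differ by an invariant function from the function equal to $\frac12$ on all edges directed towards $1$. It would then be a nonzero constant on an infinite set of pairwise incomparable edges. Such edges span a copy of $\ell^2$ in $V$, so there is no primitive in $V^*$. Hence $H^1_b(F_2;V^*)\ne0$.
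\end{remark*}

\begin{thebibliography}{99}

\bibitem{BBF} M Bestvina, K Bromberg, K Fujiwara, \emph{Bounded cohomology with coefficients in uniformly convex Banach spaces}, Comment. Math. Helv. 91 (2016).

\bibitem{BF} M Bestvina, K Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. 6 (2002) 69--89.

\bibitem{BLM} J Birman, A Lubotzky, J McCarthy, \emph{Abelian and solvable subgroups of the mapping class group}, Duke Math. J. 50 (1983).

\bibitem{Bo} B Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. 171 (2008).

\bibitem{Br} R Brooks, \emph{Some remarks on bounded cohomology}, in: Riemann surfaces and related topics, Ann. of Math. Stud. 97 (1981).

\bibitem{BM} M Burger, N Monod, \emph{Continuous bounded cohomology and applications to rigidity theory}, Geom. Funct. Anal. 12 (2002) 219--280.

\bibitem{DGO} F Dahmani, V Guirardel, D Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

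\bibitem{FPS} R Frigerio, M\,B Pozzetti, A Sisto, \emph{Extending higher-dimensional quasi-cocycles}, J. Topol. 8 (2015) 1123--1155; numbering as in arXiv:1311.7633.

\bibitem{Ha} U Hamenst\"adt, \emph{Bounded cohomology and isometry groups of hyperbolic spaces}, J. Eur. Math. Soc. 10 (2008).

\bibitem{Iv} N\,V Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc. (1992).

\bibitem{Ja} R\,C James, \emph{A separable somewhat reflexive Banach space with nonseparable dual}, Bull. Amer. Math. Soc. 80 (1974).

\bibitem{Ka} V Kaimanovich, \emph{Double ergodicity of the Poisson boundary and applications to bounded cohomology}, Geom. Funct. Anal. 13 (2003).

\bibitem{MaS} J Maher, A Sisto, \emph{Random subgroups of acylindrically hyperbolic groups and hyperbolic embeddings}, arXiv:1701.00253.

\bibitem{MT} J Maher, G Tiozzo, \emph{Random walks on weakly hyperbolic groups}, J. Reine Angew. Math. 742 (2018).

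\bibitem{Mo1} N Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer (2001).

\bibitem{Mo2} N Monod, \emph{On the bounded cohomology of semi-simple groups, $S$-arithmetic groups and products}, J. Reine Angew. Math. 640 (2010).

\bibitem{MoS} N Monod, Y Shalom, \emph{Orbit equivalence rigidity and bounded cohomology}, Ann. of Math. 164 (2006) 825--878.

\bibitem{MZ} N Monod, Z Zhou, \emph{Johnson's dimension problem, bounded cohomology of free groups, and a convex splitting}, arXiv:2612.34396.

\bibitem{Os} D Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem{Pi} G Pisier, \emph{Une propri\'et\'e de stabilit\'e de la classe des espaces ne contenant pas $\ell^1$}, C. R. Acad. Sci. Paris S\'er. A 286 (1978) 747--749.

\end{thebibliography}

\end{document}
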